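\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gtil}{\widetilde{G}}
\newcommand{\Rring}{\mathring{R}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{Scal}}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{tr}
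\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Static black holes and boundary isometries]{Static vacuum metrics with several black holes for a negative cosmological constant, and the extension of boundary isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Asymptotically flat static vacuum spacetimes contain at most one black hole. For a negative cosmological constant and toroidal infinity, Woolgar has suggested that several spherical horizons might instead be in equilibrium. We prove that this is so, for every flat torus, every number of horizons and every spacetime dimension at least four. In dimension five we also obtain solutions whose infinity is a round lens space. Both results come from a general theorem that inserts small black holes at critical points of the lapse. The force on each black hole is computed by a charge integral with cutoff functions, of the kind introduced by Gicquaud and Sakovich for the mass aspect function. As a consequence, we disprove the isometry extension property for Poincar\'e--Einstein metrics, even for simply connected fillings of a homogeneous, conformally flat boundary of positive scalar curvature.
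\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classification of static black holes is one of the oldest global problems in general relativity. Israel \cite{Israel} and Robinson \cite{Robinson} showed that an asymptotically flat static vacuum spacetime with connected horizon is the Schwarzschild solution. Bunting and Masood-ul-Alam \cite{BM} then used the positive mass theorem to rule out equilibria of several black holes.

For a negative cosmological constant the answer depends on the geometry at infinity. Uniqueness theorems for the Kottler metrics were obtained under conditions on the mass and the topology by Chru\'sciel and Simon \cite{CS}, Lee and Neves \cite{LN} and Borghini \cite{Borghini}. Recently Harvie and Wang \cite{HW} proved that, in spacetime dimension four, a static black hole with flat toroidal infinity is a Kottler metric \emph{provided that no component of the horizon is a sphere}. They leave open whether this proviso is needed, and point to the suggestion of Woolgar \cite{Woolgar} that static configurations of several spherical horizons may exist. Black holes localized in the Horowitz--Myers soliton \cite{HM} were predicted by Aharony, Minwalla and Wiseman \cite{AMW} and computed numerically by Figueras and Tunyasuvunakool \cite{FT}. To our knowledge there has been no existence proof, even for one such black hole.

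The question has a Riemannian counterpart. If all horizons have the same surface gravity, passing to periodic imaginary time produces a Poincar\'e--Einstein manifold $X$, that is, a conformally compact manifold with $\ric=-n\bg$ and $\dim X=n+1$. The \emph{isometry extension property} is the following statement:
\begin{equation}\label{eqIEP}
\parbox{0.82\textwidth}{If $\pi_1(X,\partial X)=0$, every connected group of isometries of the conformal infinity extends to a group of isometries of $X$.}
\end{equation}
It was put forward by Anderson \cite{Anderson08}, see also \cite{AH} and its erratum, and results of this kind underlie the uniqueness arguments of \cite{ACD}. As noted in \cite{HW}, it is not known under which conditions these results hold.

Our purpose is to settle both questions. We show that every flat torus of dimension $n-1\geq2$ is the conformal infinity of static vacuum metrics with any prescribed number of spherical horizons (Theorem \ref{thmTorus}). The same holds for the round lens spaces $\bS^3/\bZ_k$ with $k$ large (Theorem \ref{thmLens}). It follows that \eqref{eqIEP} is false in every dimension $n+1\geq4$. In dimension five it fails for simply connected fillings of $\bS^1\times\bS^3/\bZ_k$, so positivity of the Yamabe invariant does not restore it (Theorem \ref{thmIsometry}). All this is deduced from Theorem \ref{thmGluing}, which inserts small black holes at critical points of the lapse of any nondegenerate static background. That theorem can exploit symmetries but does not require them.

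Let us describe the idea borrowed from Gicquaud and Sakovich \cite{GS}. The mass of an asymptotically hyperbolic manifold is usually found by testing the modified Einstein tensor $\Gtil$ against $\nabla f$, where $f$ solves the overdetermined equation $\hess f=fb$ of hyperbolic space. In \cite{GS} only the trace of this equation is imposed, and surface integrals are replaced by integrals against a cutoff function $\chi$. The Bianchi identity then takes the form
\begin{equation}\label{eqBianchi}
\int\chi\,\langle\Gtil,\hess f\rangle\,d\mu=-\int\Gtil(\nabla f,\nabla\chi)\,d\mu,
\end{equation}
and the defect $\hess f-fb$ contributes a bulk term that has to be controlled. We use \eqref{eqBianchi} in the opposite direction. Near a small black hole the overdetermined equation is $\hess f=0$. It has no nonconstant solution on the Schwarzschild metric, but its trace does, and the defects $\hess f$ of these harmonic functions turn out to be exactly the obstructions to gluing. So the left hand side of \eqref{eqBianchi} is the unknown. The right hand side can be evaluated far from the horizon, where it gives Newton's force.

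Gluing constructions in which an obstruction is removed by moving the singular points are a classical tool; see \cite{Biquard13} for Einstein metrics. The works closest to ours concern a positive cosmological constant. Hintz \cite{Hintz} glued black holes into de Sitter space near future infinity, and static solutions with several black holes were recently constructed by LeFloch and Rozoy \cite{LR} and in \cite{Many}. Our method gives no multiple black holes when infinity is the round sphere, since the lapse of anti-de Sitter space has a single critical point. We make no claim about that case.

Section \ref{secPrelim} contains the definitions, the function spaces and the gauge. In Section \ref{secKernel} we determine the decaying static solutions of the linearized equation on the Schwarzschild metric. The gluing theorem is proven in Section \ref{secGluing}, with the charge integral evaluated in Section \ref{secForce}. Finally, Section \ref{secExamples} treats the toroidal and lens space infinities and the extension of isometries.

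\section{Preliminaries}\label{secPrelim}

Throughout, $n\geq3$.

\begin{definition}\label{defStatic}
A \emph{static triple} $(M,g,V)$ consists of a connected complete Riemannian $n$-manifold with compact, possibly empty, boundary and of a smooth function $V\geq0$, vanishing exactly on $\partial M$, such that
\[
\hess V=V(\ric+ng),\qquad\Delta V=nV.
\]
It has \emph{conformal infinity $(\Sigma,\hat g)$ of class $C^l$} if $M\cup\Sigma$ is a compact manifold with boundary $\partial M\sqcup\Sigma$ and, near $\Sigma$, the function $1/V$ is a $C^l$ defining function and $V^{-2}g$ extends to a $C^l$ metric inducing $\hat g$. A \emph{background} is a static triple with $\partial M=\emptyset$ and smooth conformal infinity.
\end{definition}

The components of $\partial M$ are the \emph{horizons}. On each of them $|\nabla V|$ is a positive constant, the \emph{surface gravity}. The static equations say that $g-V^2d\tau^2$, or equivalently
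\[
\bg=g+V^2d\tau^2,
\]
is Einstein with constant $-n$. Suppose that all surface gravities equal $\kappa$ and give $\tau$ the period $2\pi/\kappa$. Then $\bg$ is smooth on the manifold $X$ obtained from $M\times\bS^1$ by collapsing the circles over $\partial M$. The group $O(2)$ acts on $X$ by $\tau\mapsto\pm\tau+c$, and we call a tensor \emph{static} if it is invariant under this action. Conversely, every smooth static metric on $X$ has the form $g+V^2d\tau^2$, with $|\nabla V|=\kappa$ on $\partial M$.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{Bold metrics have dimension $n+1$. Away from the horizons, static tensors are regarded as tensors on $M\times\bR$, so that the period of $\tau$ plays no role there. The Euclidean metric of $\bR^n$ is $g_E$, the unit round metric of $\bS^{n-1}$ is $\sigma$, and its volume is $\omega_{n-1}$.}}

\subsection{Function spaces}\label{secSpaces}

Fix $\alpha\in(0,1)$. Let $d$ be a positive Lipschitz function on $(X,\bg)$ such that $|\nabla^j\mathrm{Riem}|\leq C_jd^{-2-j}$ for all $j$. On a small ball of fixed radius in $T_xX$, the map $v\mapsto\exp_x(d(x)v)$ is an immersion, and the pullback of $d(x)^{-2}\bg$ is uniformly controlled. For a symmetric $2$-tensor $h$ we let $|h|_{k,\alpha;x}$ be the $C^{k,\alpha}$ norm of the pullback of $d(x)^{-2}h$. Schauder estimates hold uniformly for these norms, with no assumption on the injectivity radius.

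If $X$ is conformally compact with defining function $\rho$ and $d\equiv1$, finiteness of $\sup_x\rho^{-\gamma}|h|_{k,\alpha;x}$ defines the usual space $C^{k,\alpha}_\gamma$. Let $\Delta_L=\nabla^*\nabla+\cdots$ be the Lichnerowicz Laplacian and set
\[
L=\tfrac12\Delta_L+n.
\]
We shall use the following result of Lee \cite[Theorem C and Proposition D]{Lee}.

\begin{proposition}\label{propLee}
On a smoothly conformally compact, asymptotically hyperbolic manifold of dimension $n+1$, the operator $L:C^{2,\alpha}_\gamma\to C^{0,\alpha}_\gamma$ is Fredholm of index zero for $0<\gamma<n$, and its kernel is the $L^2$ kernel.
\end{proposition}

As $L$ is symmetric, its range is then the annihilator of its kernel. Hence the index is still zero on tensors invariant under a compact group of isometries.

\begin{definition}
A background $(M,g,V)$ is \emph{nondegenerate} if the operator $L_0$ associated with $\bg_0=g+V^2d\tau^2$ on $M\times\bS^1$ has no nonzero static tensor in its $L^2$ kernel.
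\end{definition}

In this case $L_0$ is an isomorphism between the static parts of $C^{2,\alpha}_\gamma$ and $C^{0,\alpha}_\gamma$ for $0<\gamma<n$.

\subsection{The Einstein operator in Bianchi gauge}\label{secGauge}

Let $\beta h=-\divg h+\frac12d\tr h$ and $\delta^*\omega=\frac12\lie_{\omega^\sharp}\bg$. We recall that
\begin{equation}\label{eqIdentities}
D\ric(h)=\tfrac12\Delta_Lh-\delta^*\beta h,\qquad 2\beta\delta^*\omega=\nabla^*\nabla\omega-\ric(\omega).
\end{equation}
Following Biquard \cite{Biquard00}, given a reference metric $\bg'$ we put $\bg=\bg'+h$ and
\[
\Phi(h)=\ric(\bg)+n\bg+\delta^*_{\bg}\beta_{\bg'}h.
\]
The linearization of $\Phi$ at $0$ is the operator $L$ of $\bg'$. The next lemma is the maximum principle argument of \cite{FLW}.

\begin{lemma}\label{lmGauge}
If $h$ is smooth, $\Phi(h)=0$ and $\omega=\beta_{\bg'}h$ tends to zero at infinity, then $\ric(\bg)=-n\bg$.
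\end{lemma}

\begin{proof}
Applying $\beta_\bg$ to the equation gives $\nabla^*\nabla\omega=\ric(\omega)$, where $\ric=-n\bg-\delta^*\omega$. Therefore
\[
\tfrac12\Delta|\omega|^2=|\nabla\omega|^2+n|\omega|^2+\tfrac12\langle\omega,d|\omega|^2\rangle .
\]
So $|\omega|^2$ has no positive maximum, and $\omega=0$.
\end{proof}

\subsection{The Schwarzschild model}\label{secSchwarzschild}

For $x\in\bR^n$ with $r=|x|\geq1$, let $u=r^{2-n}$ and
\[
\bg_S=(1+u)^{\frac4{n-2}}g_E+N^2dt^2,\qquad N=\frac{1-u}{1+u}.
\]
This is a smooth Ricci-flat metric on $\bR^2\times\bS^{n-1}$ when $t$ has period $2\pi/c_n$, where $c_n=(n-2)2^{-n/(n-2)}$. In terms of the area radius $s=r(1+u)^{2/(n-2)}\geq s_0$, we have $N^2=1-(s_0/s)^{n-2}$ and
\begin{equation}\label{eqSchw}
\bg_S=w^{-2}dN^2+s^2\sigma+N^2dt^2,\qquad w=|\nabla N|=c_n(1-N^2)^{\frac{n-1}{n-2}}.
\end{equation}

For $e\in\bR^n$, the function $f_e=F(s)\langle e,x\rangle/r$ is harmonic when
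\[
s^{1-n}(s^{n-1}N^2F')'=(n-1)s^{-2}F.
\]
The solution that is analytic and positive at $s_0$ is increasing. Infinity is a regular singular point with exponents $1$ and $1-n$, so we can normalize $F$ to get $f_e=\langle e,x\rangle+O(r^{3-n})$, with the corresponding bounds on derivatives. Set
\begin{equation}\label{eqXi}
\xi_e=\hess f_e,\qquad\text{so that}\qquad|\nabla^j\xi_e|\leq C_j|e|\,r^{1-n-j}.
\end{equation}
Since $\bg_S$ is Ricci-flat, $\xi_e$ is a static trace-free solution of $\Delta_L\xi_e=0$. For $e\neq0$ it does not vanish on any open set, because it is analytic and $\bg_S$ has no parallel vector field.

\section{Decaying solutions of the linearized equation}\label{secKernel}

This section is devoted to the following proposition. It is a form of the perturbative uniqueness of the Schwarzschild metric, see Kodama \cite{Kodama}. We give a complete proof because we need it in a specific gauge and under very weak decay.

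\begin{proposition}\label{propKernel}
Let $0<\delta<n-2$. If $h$ is a static solution of $\Delta_Lh=0$ for $\bg_S$ and $|h|\leq Cr^{-\delta}$, then $h=\xi_e$ for some $e\in\bR^n$.
\end{proposition}

By elliptic estimates, $|\nabla^jh|\leq C_jr^{-\delta-j}$. The form $\beta h$ satisfies $\nabla^*\nabla\beta h=0$ and decays, so it vanishes. Thus $D\ric(h)=0$ by \eqref{eqIdentities}.

We first change the gauge. Since $h$ is static, it has no mixed components involving $dt$. Moreover $h(\partial_t,\partial_t)/N^2$ is smooth and even in $N$, while the mixed components between $dN$ and the sphere are smooth and odd. Choose a vector field $Y=Y^N\partial_N+Y^\top$ with $2NY^N=h(\partial_t,\partial_t)$, and find $Y^\top$ by integrating in $N$ from $N=0$ so as to remove the mixed components. Then $Y$ is smooth and static, and
\[
h'=h-\lie_Y\bg_S=-2\psi\,w^{-2}dN^2+s^2k_N,
\]
where $k_N$ is a family of symmetric tensors on $\bS^{n-1}$.

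For a metric $w^{-2}dN^2+\gamma_N+N^2dt^2$ with arbitrary $w$ and $\gamma_N$, let $A=\frac w2\partial_N\gamma$ and $H=\tr_\gamma A$. Ricci-flatness implies
\begin{gather}
\partial_Nw=-H,\qquad\partial_NH=-\Delta_\gamma(w^{-1})-w^{-1}|A|^2+N^{-1}H,\label{eqEvolution}\\
\divg_\gamma A-dH=N^{-1}dw,\qquad\scal_\gamma=2N^{-1}Hw+H^2-|A|^2,\label{eqConstraints}
\end{gather}
where $d$ is the differential on $\bS^{n-1}$. The linearizations of these equations hold for $h'$, and the variation of $w$ is $w\psi$.

\begin{claim}\label{clPsi}
We have $\psi=0$.
\end{claim}

\begin{proof}
Eliminating $H$ from \eqref{eqEvolution} gives
\[
\partial_N^2w-\frac{\partial_Nw}N-\frac{(\partial_Nw)^2}{(n-1)w}-\Delta_\gamma(w^{-1})=\frac{|\mathring A|^2}w .
\]
We linearize at \eqref{eqSchw}, where $\mathring A=0$. The first three terms are homogeneous in $w$, so no term of order zero appears, and we find
\begin{equation}\label{eqPsi}
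\partial_N^2\psi-\Big(\frac1N+\frac{4N}{1-N^2}\Big)\partial_N\psi+\frac{\Delta_\sigma\psi}{w^2s^2}=0.
\end{equation}
At $N=0$ the restriction of $h'$ to the normal plane is rotation invariant, and $h'(\partial_t,\partial_t)\equiv0$. Hence $\psi=0$ there.

Next, $\psi$ is the variation of $\log|\nabla N|-\log w(N)$, with $w(N)$ as in \eqref{eqSchw}. This function vanishes identically for $\bg_S$, so its variation can be computed from $h$ instead of $h'$. This gives $\psi=O(r^{n-2-\delta})=o((1-N)^{-1})$.

The function $\psi_0=N^2/(1-N^2)$ solves \eqref{eqPsi}. By the maximum principle, $|\psi|\leq\eta\psi_0$ for every $\eta>0$.
\end{proof}

\begin{claim}\label{clGauge}
The tensor $h$ is the Lie derivative of $\bg_S$ along a static vector field.
\end{claim}

\begin{proof}
By Claim \ref{clPsi} and \eqref{eqEvolution}, the variation of $H$ vanishes. The variation of the shape operator is $\frac w2\partial_Nk_N$. So $\partial_Nk_N$ is trace-free, and it is divergence-free by the first equation in \eqref{eqConstraints}.

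Decompose $k_0=\lie_Z\sigma+\phi\sigma+k_0^{TT}$, the last term being transverse and traceless. The second equation in \eqref{eqConstraints} shows that $k_0$ does not change the scalar curvature to first order, that is, $\Delta_\sigma\phi+(n-1)\phi=0$. Then $\phi\sigma=-\hess_\sigma\phi$ is itself a Lie derivative. After changing $Z$, we obtain $k_N=\lie_Z\sigma+k_N^{TT}$ with $Z$ independent of $N$.

Let $q$ be a transverse traceless tensor on $\bS^{n-1}$ with $\nabla^*\nabla q=\lambda q$, $\lambda\geq0$. For a function $a$ on the factor $\bR^2$, the warped product formulas give (see \cite{GH})
\[
\Delta_L(a\,s^2q)=\big(-\Delta a+(\lambda+2)s^{-2}a\big)s^2q .
\]
Since $\Delta_L$ is symmetric, the function $\varphi=\int_{\bS^{n-1}}\langle h,s^2q\rangle\,d\mu^\sigma$ satisfies $\Delta\varphi=(\lambda+2)s^{-2}\varphi$. It tends to zero at infinity, so it vanishes. Lie derivatives of $\bg_S$ do not contribute to $\varphi$, hence $k_N^{TT}$ is orthogonal to every such $q$. Thus $k_N^{TT}=0$ and $h=\lie_{Y+Z}\bg_S$.
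\end{proof}

\begin{proof}[Proof of Proposition \ref{propKernel}]
Write $h=\lie_Y\bg_S$ with $Y$ static. The usual expression of $\nabla^2Y$ in terms of the curvature and of $\nabla h$ gives
\[
|\nabla^2Y|\leq C(r^{-n}|Y|+r^{-1-\delta}).
\]
Gronwall's lemma along radial geodesics shows that $\nabla Y$ is bounded. In the coordinates $x$ we then have $\partial^2Y=O(r^{-1-\delta})$. So $\partial Y$ converges at infinity to a constant matrix, which is antisymmetric because $h$ decays. Subtracting the corresponding rotation, which is a Killing field, we may assume that $\partial Y=O(r^{-\delta'})$ and $Y=O(r^{1-\delta'})$, where $\delta'=\min\{\delta,1/2\}$.

Since $\beta h=0$, we have $\nabla^*\nabla Y=0$. In coordinates this gives $\Delta_{g_E}Y^i=O(r^{-2-\delta'})$. Therefore $Y^i$ is the sum of a decaying function and of a Euclidean harmonic function of sublinear growth on an exterior domain. Hence $Y$ has a limit $e/2$ at infinity. The field $Y-\frac12\nabla f_e$ is harmonic and decays, so it is zero, and $h=\hess f_e$.
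\end{proof}

\section{Insertion of small black holes}\label{secGluing}

We now come to the general existence result.

\begin{theorem}\label{thmGluing}
Let $(M,g,V)$ be a nondegenerate background with conformal infinity $(\Sigma,\hat g)$. Let $G$ be a finite group acting by isometries that preserve $V$, and let $P_0$ be a finite nonempty $G$-invariant set of critical points of $V$. For $p\in P_0$, let $F_p\subset T_pM$ be the subspace fixed by the stabilizer of $p$, and assume that $\hess V$ is nondegenerate on $F_p$.

Then for every sufficiently large $\kappa$ there is a static triple with conformal infinity $(\Sigma,\hat g)$ of class $C^2$, defined on the complement in $M$ of $\#P_0$ disjoint balls, all of whose horizons have surface gravity $\kappa$. As $\kappa\to\infty$, these triples converge to the background in $C^2_{loc}(M\setminus P_0)$.
\end{theorem}

When $G$ is trivial, the hypothesis is that the critical points are nondegenerate. The group serves to handle lapses whose critical set has positive dimension.

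\subsection{An approximate solution}\label{secApprox}

Choose representatives $p_1,\ldots,p_l$ of the orbits in $P_0$ and let $\cF=\bigoplus_iF_{p_i}$. For $z$ in a small closed ball of $\cF$, let $P=P(z)$ be the union of the orbits of the points $\exp_{p_i}z_i$. These points have the same stabilizers as the $p_i$. \emph{All estimates below are uniform in $z$.}

Near $p\in P$ we use normal coordinates $x$, and we set $r=|x|$ and $t=V(p)\tau$. Fix $r_0>0$, small compared with the injectivity radius at these points and with their mutual distances. Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and write $\chi_a=\chi(r/a)$. Let
\[
\eps=c_n/\kappa,\qquad\eps_p=V(p)\,\eps,\qquad u=\chi_{r_0}(\eps_p/r)^{n-2}.
\]
On $\{\eps_p\leq r\leq2r_0\}$ we define
\[
g_\eps=(1+u)^{\frac4{n-2}}\big(g+\chi_{4\eps_p}(g_E-g)\big),\qquad V_\eps=\frac{1-u}{1+u}\big(V+\chi_{4\eps_p}(V(p)-V)\big),
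\]
and away from these regions we keep $(g,V)$. For $r\leq4\eps_p$, the metric $\bg_\eps=g_\eps+V_\eps^2d\tau^2$ is the Schwarzschild metric rescaled by $\eps_p$, which we denote by $\bg_{S,p}$. So if $\tau$ has period $2\pi/\kappa$, then $\bg_\eps$ is a smooth metric on the manifold $X$ associated with $M\setminus\bigcup_pB(p,\eps_p)$. It is invariant under $O(2)\times G$, and so are all the unknown tensors considered below.

We apply Section \ref{secSpaces} with $d=\min\{\dist_g(\cdot,P),2r_0\}$, and we set
\[
\delta=n-\tfrac{11}4,\qquad\gamma=\tfrac52,\qquad\|h\|_{k,\nu}=\sup_{x\in X}d^{\,\nu}V^\gamma|h|_{k,\alpha;x}.
\]
Note that $0<\delta<n-2$ and $2<\gamma<n$. Let
\[
\cE=\ric(\bg_\eps)+n\bg_\eps,\qquad\Gtil=\cE-\tfrac12(\tr\cE)\bg_\eps .
\]
The tensor $\Gtil$ is divergence-free.

\begin{lemma}\label{lmError}
The tensor $\cE$ is supported in the regions $\{r\leq2r_0\}$, where $|\cE|_{0,\alpha;x}\leq C\eps^{n-2}r^{1-n}$. In particular $\|\cE\|_{0,\delta+2}\leq C\eps^{n-2}$. Moreover, let $a=d\log V(p)$. For $8\eps_p\leq r\leq r_0$, the components of $\Gtil$ tangent to $M$ are
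\begin{equation}\label{eqCross}
\Gtil=\frac{2(n-1)}{n-2}\big(du\otimes a+a\otimes du-\langle du,a\rangle g_E\big)+O(u+u^2/r).
\end{equation}
\end{lemma}

\begin{proof}
For $r\leq r_0$ we have $\bg_\eps-\bg_{S,p}=O(r)$ in scale invariant norms. So $\cE=O(\eps^{-1})$ for $r\leq8\eps_p$. For $r_0\leq r\leq2r_0$ we have $\bg_\eps-\bg_0=O(\eps^{n-2})$.

In the remaining region, the metric is determined by $u$ and by the pair $k=(g-g_E,\log V-\log V(p))$. Its Ricci tensor is $r^{-2}$ times a smooth function of the scale invariant $2$-jets of $u$ and $k$. It vanishes when $k$ is replaced by $0$, and it equals $-n\bg_0$ when $u$ is replaced by $0$. By Taylor's formula, $\ric(\bg_\eps)+n\bg_0$ is the part of the Ricci tensor that is bilinear in $(u,k)$, up to an error $O(u^2/r+u)$. Now $k=(0,\ell)+O(r^2)$ with $\ell(x)=a(x)$. So $\cE$ is the term bilinear in $(u,\ell)$, up to the same error. This proves the bounds, since $\delta+2+1-n>0$.

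To compute the bilinear term, take the metric $e^{2\phi}g_E+e^{2U}dt^2$ with $\phi=\frac2{n-2}u$ and $U=-(n-2)\phi+\ell$. The spatial components of its Einstein tensor are those of $e^{2\phi}g_E$, which do not involve $\ell$, plus $-B+(\tr B)e^{2\phi}g_E$, where $B=\hess U+dU\otimes dU$. The bilinear part of $B$ is
\[
-(n-1)(d\phi\otimes a+a\otimes d\phi)+\langle d\phi,a\rangle g_E,
\]
whose trace is $(2-n)\langle d\phi,a\rangle$. This gives \eqref{eqCross}.
\end{proof}

\subsection{A uniform isomorphism theorem}\label{secIso}

Let $L_\eps$ be the operator $L$ of $\bg_\eps$. For $p\in P$ and $e\in T_pM$, put $f_{p,e}(x)=\eps_pf_e(x/\eps_p)$. Let $\xi_{p,e}$ be its Hessian for $\bg_{S,p}$, and set
\[
S_{p,e}=\eps_p^{-2}\chi_{2\eps_p}\xi_{p,e}.
\]
Let $d\mu_p$ be the Riemannian measure of $\bg_\eps$ divided by the period of $t$. By scaling and rotation invariance, there is a constant $c_0>0$, depending only on $n$ and $\chi$, such that
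\begin{equation}\label{eqGram}
\int\langle S_{p,e},\xi_{p,e'}\rangle\,d\mu_p=c_0\,\eps_p^{n-4}\langle e,e'\rangle .
\end{equation}
For a $G$-equivariant family $v=(v_p)_{p\in P}$ of tangent vectors we write $S_v=\sum_pS_{p,v_p}$. Then $\|S_v\|_{0,\delta+2}\leq C\eps^{\delta-1}|v|$. Parallel transport from the points $p_i$ identifies the space of such families with $\cF$.

\begin{proposition}\label{propIso}
Let $\eps$ be small. For every invariant $\theta$ with $\|\theta\|_{0,\delta+2}<\infty$, there is a unique pair $(h,v)$, with $h$ invariant, $\|h\|_{2,\delta}<\infty$ and $v\in\cF$, such that
\begin{equation}\label{eqLinear}
L_\eps h=\theta+S_v,\qquad\int\langle h,S_{p,e}\rangle\,d\mu_p=0\quad\text{for all }p\in P,\ e\in T_pM.
\end{equation}
It satisfies $\|h\|_{2,\delta}+\eps^{\delta-1}|v|\leq C\|\theta\|_{0,\delta+2}$, with $C$ independent of $\eps$.
\end{proposition}

For invariant $h$, the orthogonality conditions amount to $\dim\cF$ equations. So, by Proposition \ref{propLee}, the problem \eqref{eqLinear} has index zero, and it suffices to prove the estimate. We do so in two claims. From now on
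\[
R=\sqrt\eps .
\]

\begin{claim}\label{clV}
For every unit vector $e\in T_pM$,
\begin{equation}\label{eqPairing}
\Big|\int\langle L_\eps h,\chi_R\xi_{p,e}\rangle\,d\mu_p\Big|\leq C\big(\eps^{n-2-\delta}+\eps^{n-2}R^{-1-\delta}\big)\|h\|_{2,\delta}.
\end{equation}
Solutions of \eqref{eqLinear} satisfy $\eps^{\delta-1}|v|\leq C\|\theta\|_{0,\delta+2}+o(1)\|h\|_{2,\delta}$ as $\eps\to0$.
\end{claim}

\begin{proof}
By \eqref{eqXi} we have $|\xi_{p,e}|\leq C\eps^{n-2}r^{1-n}$. The Lichnerowicz Laplacian of $\bg_{S,p}$ annihilates $\xi_{p,e}$, and $\bg_\eps-\bg_{S,p}=O(r)$. Hence
\[
|L_\eps(\chi_R\xi_{p,e})|\leq C\eps^{n-2}\big(r^{-n}+R^{-n-1}\mathbf 1_{\{R\leq r\leq2R\}}\big).
\]
Integration by parts and the bound $|h|\leq Cr^{-\delta}\|h\|_{2,\delta}$ give \eqref{eqPairing}. Similarly,
\[
\Big|\int\langle\theta,\chi_R\xi_{p,e}\rangle\,d\mu_p\Big|\leq C\eps^{n-3-\delta}\|\theta\|_{0,\delta+2}.
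\]
Pair \eqref{eqLinear} with $\chi_R\xi_{p,e}$, use \eqref{eqGram} and divide by $\eps^{n-3-\delta}$. The coefficient of $\|h\|_{2,\delta}$ is then at most $C(\eps+(\eps/R)^{1+\delta})$.
\end{proof}

\begin{claim}\label{clH}
For small $\eps$, invariant tensors satisfying the orthogonality conditions in \eqref{eqLinear} obey $\|h\|_{2,\delta}\leq C\|L_\eps h\|_{0,\delta+2}$.
\end{claim}

\begin{proof}
Otherwise there are $\eps_i\to0$, a convergent sequence of parameters $z_i$, and tensors $h_i$ with $\|h_i\|_{2,\delta}=1$ and $\|L_{\eps_i}h_i\|_{0,\delta+2}\to0$. By Schauder estimates there are points $x_i$ at which $d^{\,\delta}V^\gamma|h_i|\geq c>0$. We pass to subsequences freely.

Away from the limiting set $P$, the $h_i$ converge in $C^2_{loc}$ to a static solution of $L_0h=0$ with $|h|\leq Cd^{-\delta}V^{-\gamma}$. Since $\delta<n-2$, the equation holds across $P\times\bR$ in the sense of distributions. So $h$ is smooth, and nondegeneracy gives $h=0$.

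Let $\zeta$ be a fixed function on $M$ that vanishes where $\bg_{\eps_i}\neq\bg_0$ and equals $1$ outside a compact set. Then $L_0(\zeta h_i)=\zeta L_{\eps_i}h_i+[L_0,\zeta]h_i$ tends to zero in $C^{0,\alpha}_\gamma$. Hence $\zeta h_i\to0$ in $C^{2,\alpha}_\gamma$. It follows that $d(x_i)\to0$.

Suppose that $d(x_i)/\eps_i\to\infty$. Rescale the metric by $d(x_i)^{-2}$ and $h_i$ by $d(x_i)^{\delta-2}$. In the limit we get a nonzero $t$-independent tensor on flat $(\bR^n\setminus\{0\})\times\bR$, whose components are harmonic and bounded by $Cr^{-\delta}$. This is impossible for $0<\delta<n-2$.

Suppose finally that $d(x_i)/\eps_i$ is bounded. Rescaling by $\eps_p$ instead, we get a nonzero static solution of $\Delta_Lh=0$ for $\bg_S$ with $|h|\leq Cr^{-\delta}$. By Proposition \ref{propKernel}, $h=\xi_e$. The orthogonality conditions pass to the limit and force $e=0$, a contradiction.
\end{proof}

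Claim \ref{clH} gives $\|h\|_{2,\delta}\leq C(\|\theta\|_{0,\delta+2}+\eps^{\delta-1}|v|)$. Together with Claim \ref{clV}, this proves Proposition \ref{propIso}.

We now turn to the nonlinear equation, with $\bg_\eps$ as reference metric. Write $\Phi(h)=\cE+L_\eps h+Q(h)$. As long as $\eps^{-\delta}\|h\|_{2,\delta}$ and $\eps^{-\delta}\|h'\|_{2,\delta}$ are small, the local charts of Section \ref{secSpaces} give
\begin{align}
|Q(h)|&\leq Cd^{-2\delta-2}\|h\|_{2,\delta}^2,\label{eqQ}\\
\|Q(h)-Q(h')\|_{0,\delta+2}&\leq C\eps^{-\delta}\big(\|h\|_{2,\delta}+\|h'\|_{2,\delta}\big)\|h-h'\|_{2,\delta}.\nonumber
\end{align}
Note that $\eps^{-\delta}\eps^{n-2}=\eps^{3/4}$. By Lemma \ref{lmError} and Proposition \ref{propIso}, the map sending $h$ to the solution of \eqref{eqLinear} with $\theta=-\cE-Q(h)$ is therefore a contraction of a ball of radius $C\eps^{n-2}$. We have obtained the following result.

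\begin{proposition}\label{propReduced}
For small $\eps$ and every $z$, there are an invariant tensor $h$ and a vector $v=v(\eps,z)\in\cF$ such that
\[
\Phi(h)=S_v,\qquad\|h\|_{2,\delta}\leq C\eps^{n-2}.
\]
For fixed $\eps$, the vector $v$ depends continuously on $z$.
\end{proposition}

For the last assertion, identify the manifolds $X$ by equivariant diffeomorphisms that depend smoothly on $z$ and are the identity outside a compact set. The contraction then depends continuously on $z$, and so does its fixed point.

\subsection{The force as a charge integral}\label{secForce}

It remains to choose $z$ so that $v=0$. The leading part of $v$ is the pairing of $\cE$ with $\xi_{p,e}$. That integral is dominated by the region $r\sim\eps$, where $\cE$ depends on the details of the interpolation. Identity \eqref{eqBianchi} moves it to the region $r\sim R$, where \eqref{eqCross} is available.

\begin{proposition}\label{propForce}
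For $p\in P$ and every unit vector $e\in T_pM$, we have, as $\eps\to0$,
\[
\int\chi_R\langle\cE,\xi_{p,e}\rangle\,d\mu_p=-2(n-1)\omega_{n-1}\,\eps_p^{n-2}\big(d\log V(p)(e)+o(1)\big).
\]
\end{proposition}

\begin{proof}
Let $f=f_{p,e}$. Its gradient is bounded, and the connections of $\bg_\eps$ and $\bg_{S,p}$ differ by a bounded tensor. So, with all operations taken for $\bg_\eps$, both $\hess f-\xi_{p,e}$ and $\tr\xi_{p,e}$ are bounded on $\{r\leq2R\}$. By Lemma \ref{lmError}, $\int\chi_R|\cE|\,d\mu_p\leq C\eps^{n-2}R$. Since $\Gtil$ is divergence-free and $\chi_R$ has compact support in $X$, we get
\begin{align*}
\int\chi_R\langle\cE,\xi_{p,e}\rangle\,d\mu_p&=\int\chi_R\langle\Gtil,\hess f\rangle\,d\mu_p+O(\eps^{n-2}R)\\
&=-\int\Gtil(\nabla f,\nabla\chi_R)\,d\mu_p+O(\eps^{n-2}R).
\end{align*}
On $\{R\leq r\leq2R\}$ we have $\nabla f=e+o(1)$ and $d\mu_p=(1+o(1))\,dx$, and the metric is asymptotically Euclidean as $\eps\to0$. The remainder in \eqref{eqCross} contributes at most $C\eps^{n-2}(R+(\eps/R)^{n-2})$. Because $u$ is radial, the main term of \eqref{eqCross} evaluated on $(e,\partial_r)$ is
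\[
\frac{2(n-1)}{n-2}\,\partial_ru\;a(e)=-2(n-1)\eps_p^{n-2}r^{1-n}a(e).
\]
We multiply by $-\partial_r\chi_R$, whose integral in $r$ is $1$, and integrate over the annulus.
\end{proof}

The mass of $\bg_{S,p}$ is $m=2\eps_p^{n-2}$. So the charge is a dimensional constant times the Newtonian force $-m\nabla\log V$.

\begin{proof}[Proof of Theorem \ref{thmGluing}]
Pair the equation $\cE+L_\eps h+Q(h)=S_v$ of Proposition \ref{propReduced} with $\chi_R\xi_{p,e}$. By \eqref{eqPairing}, the linear term contributes at most
\[
C\eps^{n-2}\big(\eps^{3/4}+\eps^{n-2}R^{-1-\delta}\big)=o(\eps^{n-2}),
\]
because $1+\delta<2(n-2)$. By \eqref{eqQ}, the quadratic term contributes at most
\[
C\eps^{3(n-2)}\int_{\eps_p}^{2R}r^{-2\delta-2}\,dr\leq C\eps^{n-2+\frac12}.
\]
From \eqref{eqGram} and Proposition \ref{propForce} we conclude that, uniformly in $z$,
\begin{equation}\label{eqBalance}
-\frac{c_0}{2(n-1)\omega_{n-1}}\,\eps_p^{-2}\,v_p=\nabla\log V(p)+o(1).
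\end{equation}

The family $(\nabla\log V(p))_{p\in P(z)}$ is equivariant, so it defines a map from a ball of $\cF$ to $\cF$. This map vanishes at $z=0$, and its differential there is invertible by the hypothesis on $\hess V$. It therefore has degree $\pm1$ on every small ball centered at $0$. By \eqref{eqBalance} and the continuity of $v$, there is for all small $\eps$ a parameter $z_\eps$ with $v(\eps,z_\eps)=0$, and $z_\eps\to0$. If $\cF=\{0\}$, there is nothing to choose.

For this parameter, $\Phi(h)=0$. We have $|h|\leq C\eps^{3/4}$, so $\bg=\bg_\eps+h$ is a metric and the equation is elliptic. Thus $h$ is smooth, and Lemma \ref{lmGauge} shows that $\bg$ is Einstein. Being a smooth static metric on $X$, it comes from a static triple whose horizons all have surface gravity $\kappa$.

Since $\gamma>2$, the tensor $V^{-2}h$ extends to the conformal boundary as a $C^2$ tensor that vanishes there to second order. So the conformal infinity is $(\Sigma,\hat g)$ and is of class $C^2$. Convergence to the background follows from $\|h\|_{2,\delta}\leq C\eps^{n-2}$ and $z_\eps\to0$.
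\end{proof}

\begin{remark}
If $\bg_0$ has negative sectional curvature, the background is nondegenerate \cite[Theorem A]{Lee}. Also $\hess V>0$, since $-V^{-1}\hess V$ gives the curvatures of the planes containing $\partial_\tau$. Theorem \ref{thmGluing} then applies at the minimum of $V$, with no symmetry at all.
\end{remark}

\section{Black holes with homogeneous conformal infinity}\label{secExamples}

\subsection{Two families of backgrounds}\label{secBackgrounds}

For an Einstein metric we have $2L=\nabla^*\nabla-2\Rring$, where $\Rring$ is the action of the curvature on symmetric tensors, normalized by $\Rring\bg=\ric$. Let $\Lambda(x)$ be the largest eigenvalue of $2\Rring$ on trace-free tensors at $x$.

\begin{lemma}\label{lmBarrier}
A background is nondegenerate if there is a smooth positive function $\varphi$ on $M$, comparable to $V^{-b}$ for some $b<n$, such that $-\Delta_{\bg_0}\varphi\geq\Lambda\varphi$.
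\end{lemma}

\begin{proof}
Let $h$ be in the $L^2$ kernel of $L_0$. By Proposition \ref{propLee}, $|h|/\varphi\to0$ at infinity. The trace of $h$ satisfies $\Delta\tr h=2n\tr h$, so it vanishes. Where $h\neq0$, Kato's inequality gives $\Delta|h|\geq-\Lambda|h|$, hence $\divg(\varphi^2\nabla(|h|/\varphi))\geq0$. By the strong maximum principle, $|h|/\varphi$ cannot attain a positive maximum.
\end{proof}

We first consider the Horowitz--Myers solitons \cite{HM}. Write a flat torus as $\bR^{n-1}/\Gamma$, with orthonormal coordinates $y^1,\ldots,y^{n-1}$ chosen so that a primitive vector of $\Gamma$ points along the first axis. Let its length be $4\pi/(n\varrho_0)$. For $\varrho\geq\varrho_0$, set $Z=(\varrho_0/\varrho)^n$ and
\begin{equation}\label{eqHM}
g=\frac{d\varrho^2}{\varrho^2(1-Z)}+\varrho^2(1-Z)(dy^1)^2+\varrho^2\sum_{i\geq2}(dy^i)^2,\qquad V=\varrho .
\end{equation}
The $y^1$-circles collapse smoothly at $\varrho=\varrho_0$. The result is a background on $\bR^2\times T^{n-2}$ whose conformal infinity is the given torus. Its nondegeneracy is closely related to the linear analysis in \cite{Anderson06,Bamler}, and it has a short proof.

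\begin{lemma}\label{lmHM}
For \eqref{eqHM} we have $\Lambda=2+(n+1)(n-2)Z$, and the background is nondegenerate.
\end{lemma}

\begin{proof}
The curvature operator of $\bg_0$ is diagonal in the coordinate frame. Let $\Pi$ be the plane spanned by $\partial_\varrho$ and $\partial_{y^1}$. The sectional curvatures $K_{ij}$ of the coordinate planes are
\[
-1+\tfrac{(n-1)(n-2)}2Z,\qquad-1-\tfrac{n-2}2Z,\qquad-1+Z,
\]
according as two, one or none of the two directions lie in $\Pi$. In an orthonormal frame, $(\Rring h)_{ii}=\sum_jK_{ij}h_{jj}$, and $(\Rring h)_{ij}=-K_{ij}h_{ij}$ for $i\neq j$. So the eigenvalues of $\Rring$ on trace-free tensors are the numbers $-K_{ij}$ and $1+\frac{(n+1)(n-2)}2Z$. The latter belongs to the tensor that is a multiple of the metric on each of $\Pi$ and $\Pi^\perp$, and it is the largest.

For a function of $\varrho$ we have $\Delta_{\bg_0}\varphi=\varrho^{1-n}(\varrho^{n+1}(1-Z)\varphi')'$. Hence
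\[
-\varrho^{b}\Delta_{\bg_0}\varrho^{-b}=b(n-b)+b^2Z .
\]
For $b=n-1$, the right hand side exceeds $\Lambda$ by $(n-3)(1-Z)\geq0$, and Lemma \ref{lmBarrier} applies.
\end{proof}

\begin{theorem}\label{thmTorus}
Let $(T^{n-1},\hat g)$ be a flat torus, $n\geq3$, and let $J\geq1$. For every sufficiently large $\kappa$, there is a static triple with conformal infinity $(T^{n-1},\hat g)$ whose boundary consists of exactly $J$ spheres, all of surface gravity $\kappa$.
\end{theorem}

\begin{proof}
The lapse of \eqref{eqHM} is minimal on the core $\{\varrho=\varrho_0\}\simeq T^{n-2}$, and $\hess V$ is positive definite on the normal planes of the core. Choose a translation of order $J$ of $T^{n-1}$ that also acts with order $J$ on the core. Let $G$ be the finite group generated by this translation and by $y\mapsto-y$, and let $P_0$ be the orbit of the point $y=0$ of the core.

The set $P_0$ has $J$ points. Each of them is fixed by an element of $G$ acting as $-\mathrm{Id}$ on the tangent space of the core. So $F_p$ is contained in the normal plane, where $\hess V>0$. We conclude by Lemma \ref{lmHM} and Theorem \ref{thmGluing}.
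\end{proof}

For $n=3$ this confirms Woolgar's suggestion. It also shows that spherical horizons cannot be allowed in the uniqueness theorem of Harvie and Wang, even when the horizon is connected.

Our second family consists of the solitons of Clarkson and Mann \cite{CM}. Let $n=4$ and $k\geq3$, and let $\sigma_1,\sigma_2,\sigma_3$ be the standard left-invariant forms on $SU(2)$, so that $\sigma=\frac14\sum\sigma_i^2$. Let $\bZ_k$ act along the Hopf fibres dual to $\sigma_3$. For $\varrho\geq\varrho_0=\sqrt{k^2/4-1}$, set $Z=(\varrho_0/\varrho)^4$ and
\begin{equation}\label{eqCM}
g=\frac{d\varrho^2}{(1+\varrho^2)(1-Z)}+\frac{\varrho^2}4\big(\sigma_1^2+\sigma_2^2+(1-Z)\sigma_3^2\big),\qquad V=\sqrt{1+\varrho^2}.
\end{equation}
This is a background on the plane bundle of degree $-k$ over $\bS^2$. Its conformal infinity is the round lens space $\bS^3/\bZ_k$.

\begin{lemma}\label{lmCM}
The background \eqref{eqCM} is nondegenerate for all sufficiently large $k$.
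\end{lemma}

\begin{proof}
Use the orthonormal frame with $e_0$ along $\partial_\varrho$, with $e_1,e_2,e_3$ along the duals of the $\sigma_i$, and with $e_4$ along $\partial_\tau$. The sectional curvatures are
\begin{gather*}
K_{03}=-1+3Z+\frac{4Z}{\varrho^2},\qquad K_{12}=-1+Z+\frac{4Z}{\varrho^2},\\
K_{01}=K_{02}=K_{13}=K_{23}=-1-Z-\frac{2Z}{\varrho^2},\\
K_{04}=K_{34}=-1-Z,\qquad K_{14}=K_{24}=-1+Z .
\end{gather*}
The only other nonzero components have the four distinct indices $0,1,2,3$, and they are bounded by $4ZV/\varrho^2$. Up to $O(1/k)$, uniformly on $M$, this is the curvature tensor found in Lemma \ref{lmHM} for $n=4$. Hence $\Lambda=2+10Z+O(1/k)$.

For a function of $\varrho$ we have $\Delta_{\bg_0}\varphi=\varrho^{-3}(\varrho^3(1+\varrho^2)(1-Z)\varphi')'$, so
\[
-\varrho^b\Delta_{\bg_0}\varrho^{-b}=b(4-b)+b^2Z+\frac{b(2-b)+b(2+b)Z}{\varrho^2}.
\]
For $b=13/4$ this is $\frac{39}{16}+\frac{169}{16}Z+O(k^{-2})$, which exceeds $\Lambda$ when $k$ is large. Lemma \ref{lmBarrier} applies.
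\end{proof}

\begin{theorem}\label{thmLens}
There is $k_0$ with the following property. For all $k\geq k_0$, all $J\geq1$ and all sufficiently large $\kappa$, there is a four-dimensional static triple whose conformal infinity is the round lens space $\bS^3/\bZ_k$ and whose boundary consists of exactly $J$ three-spheres, all of surface gravity $\kappa$.
\end{theorem}

\begin{proof}
The lapse of \eqref{eqCM} is minimal on the zero section $\bS^2$, and $\hess V=2Vg$ on its normal planes. The group $SU(2)$ acts by isometries preserving $V$, and it acts on the zero section through $SO(3)$. Let $P_0$ consist of $J$ equally spaced points on an equator. Let $G\subset SU(2)$ be the preimage of the dihedral group of order $2J$ that permutes these points and contains the half-turn about each of them. As in the previous proof, $F_p$ lies in the normal plane. Lemma \ref{lmCM} and Theorem \ref{thmGluing} give the result.
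\end{proof}

\subsection{Boundary isometries that do not extend}\label{secIsometry}

Let $(X,\bg)$ be the Poincar\'e--Einstein manifold associated with one of the triples of Theorem \ref{thmTorus} or Theorem \ref{thmLens}. Its conformal infinity is the Riemannian product $\bS^1\times\Sigma$, where the circle has length $2\pi/\kappa$. Set $\cG=T^n$ in the first case and $\cG=\bS^1\times SU(2)$ in the second. This connected group has dimension $n$ and acts transitively by isometries on $\bS^1\times\Sigma$.

\begin{theorem}\label{thmIsometry}
In both cases $\pi_1(X,\partial X)=0$, and in the second case $X$ is simply connected. There is no isometric action of $\cG$ on $X$ that extends continuously to the given action on the conformal infinity. In particular, \eqref{eqIEP} is false in every dimension $n+1\geq4$.
\end{theorem}

\begin{proof}
Let $M$ be the background and let $M^\circ$ be the complement of the $J$ balls. Then $X$ is the union of $M^\circ\times\bS^1$ and of $J$ copies of $\bS^{n-1}\times D^2$. By van Kampen's theorem, $\pi_1(X)\simeq\pi_1(M)$. This group is $\bZ^{n-2}$ in the first case and trivial in the second, and $\pi_1(\partial X)$ maps onto it.

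The circles over a ray from a horizon to infinity sweep out a properly embedded plane, which meets that horizon once, transversally. Hence $H_{n-1}(X;\bZ_2)\neq0$. In the second case we also have $H_2(X;\bZ_2)\neq0$. Indeed, collapsing each horizon to a point gives a map $X\to M$ that has a section over $M^\circ$, and $H_2(M^\circ;\bZ_2)$ maps onto $H_2(M;\bZ_2)=\bZ_2$.

Suppose that the action extends. Boundary points have finite stabilizers. By the slice theorem \cite[Chapter II]{Bredon}, so do nearby points of $X$. The action on $X$ therefore has orbits of codimension one. Since $X$ has exactly one end, the orbit space is a half-line, and $X$ is a vector bundle over an orbit $O$, see \cite{Mostert}. In particular $X$ is homotopy equivalent to $O$.

In the first case $O$ is a torus with fundamental group $\bZ^{n-2}$, so $H_{n-1}(O;\bZ_2)=0$, a contradiction. In the second case $O$ is simply connected, so $SU(2)$ acts transitively on it, and $O$ is a point, $\bS^2$ or $\bS^3$. None of these has nonzero homology in both degrees $2$ and $3$.
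\end{proof}

\begin{thebibliography}{99}

\bibitem{AMW} O.~Aharony, S.~Minwalla and T.~Wiseman, \emph{Plasma-balls in large $N$ gauge theories and localized black holes}, Class. Quantum Grav. \textbf{23} (2006).

\bibitem{Anderson06} M.~T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. \textbf{73} (2006).

\bibitem{Anderson08} M.~T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. \textbf{18} (2008).

\bibitem{ACD} M.~T. Anderson, P.~T. Chru\'sciel and E.~Delay, \emph{Non-trivial, static, geodesically complete, vacuum space-times with a negative cosmological constant}, JHEP \textbf{10} (2002), 063.

\bibitem{AH} M.~T. Anderson and M.~Herzlich, \emph{Unique continuation results for Ricci curvature and applications}, J. Geom. Phys. \textbf{58} (2008); erratum, \textbf{60} (2010).

\bibitem{Bamler} R.~H. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. \textbf{14} (2012).

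\bibitem{Biquard00} O.~Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).

\bibitem{Biquard13} O.~Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. \textbf{192} (2013).

\bibitem{Borghini} S.~Borghini, \emph{Static black hole uniqueness for nonpositive masses}, arXiv:2008.09578.

\bibitem{Bredon} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{BM} G.~L. Bunting and A.~K.~M. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativity Gravitation \textbf{19} (1987).

\bibitem{CS} P.~T. Chru\'sciel and W.~Simon, \emph{Towards the classification of static vacuum spacetimes with negative cosmological constant}, J. Math. Phys. \textbf{42} (2001).

\bibitem{CM} R.~Clarkson and R.~B. Mann, \emph{Soliton solutions to the Einstein equations in five dimensions}, Phys. Rev. Lett. \textbf{96} (2006).

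\bibitem{FLW} P.~Figueras, J.~Lucietti and T.~Wiseman, \emph{Ricci solitons, Ricci flow and strongly coupled CFT in the Schwarzschild Unruh or Boulware vacua}, Class. Quantum Grav. \textbf{28} (2011).

\bibitem{FT} P.~Figueras and S.~Tunyasuvunakool, \emph{Localized plasma balls}, JHEP \textbf{06} (2014).

\bibitem{GH} G.~Gibbons and S.~A. Hartnoll, \emph{A gravitational instability in higher dimensions}, Phys. Rev. D \textbf{66} (2002).

\bibitem{GS} R.~Gicquaud and A.~Sakovich, \emph{A definition of the mass aspect function for weakly regular asymptotically hyperbolic manifolds}, arXiv preprint (February 2025).

\bibitem{HW} B.~Harvie and Y.-K. Wang, \emph{On the geometry and uniqueness of asymptotically locally hyperbolic static vacuum black holes}, arXiv:2509.18026.

\bibitem{Hintz} P.~Hintz, \emph{Black hole gluing in de Sitter space}, Comm. Partial Differential Equations \textbf{46} (2021).

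\bibitem{HM} G.~T. Horowitz and R.~C. Myers, \emph{The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D \textbf{59} (1998).

\bibitem{Israel} W.~Israel, \emph{Event horizons in static vacuum space-times}, Phys. Rev. \textbf{164} (1967).

\bibitem{Kodama} H.~Kodama, \emph{Perturbative uniqueness of black holes near the static limit in all dimensions}, Progr. Theoret. Phys. \textbf{112} (2004).

\bibitem{LN} D.~A. Lee and A.~Neves, \emph{The Penrose inequality for asymptotically locally hyperbolic spaces with nonpositive mass}, Comm. Math. Phys. \textbf{339} (2015).

\bibitem{Lee} J.~M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006), no.~864.

\bibitem{LR} P.~G. LeFloch and L.~Rozoy, \emph{Existence of static axisymmetric solutions to the Einstein equations}, arXiv:2610.34555; \emph{Schwarzschild--de Sitter space is not rigid}, arXiv:2611.31019.

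\bibitem{Mostert} P.~S. Mostert, \emph{On a compact Lie group acting on a manifold}, Ann. of Math. \textbf{65} (1957).

\bibitem{Robinson} D.~C. Robinson, \emph{A simple proof of the generalization of Israel's theorem}, Gen. Relativity Gravitation \textbf{8} (1977).

\bibitem{Many} \emph{Static systems with many black holes and positive cosmological constant}, arXiv:2612.13691.

\bibitem{Woolgar} E.~Woolgar, \emph{The rigid Horowitz--Myers conjecture}, JHEP \textbf{03} (2017).

\end{thebibliography}

\end{document}
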